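\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ol}{\overline}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Defocusing DSII with non-decaying data]{A Nonlinear Stationary Phase Theorem with Applications to Global Well-Posedness for the Defocusing Davey--Stewartson Equation with Non-Decaying Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
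We prove global well-posedness of the defocusing Davey--Stewartson II equation on the plane for arbitrary data in the uniformly local Sobolev space $H^s_{ul}$, $s>2$. No decay, periodicity or smallness is assumed. The solutions satisfy $\|q(t)\|_{L^\infty}\lesssim\jp t^{1/(s-1)}$, and this rate is attained. In particular, bounded smooth data give global solutions whose amplitude grows more slowly than any power of $t$, although the best such bound for the linear flow is of order $t$. Smooth quasi-periodic data give global solutions that are quasi-periodic in space, with no Diophantine condition. The main ingredient is a stationary phase estimate for the scattering transform which does not depend on the mass of the potential.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Davey--Stewartson systems describe the slow modulation of a train of surface water waves \cite{DS}. One member of the family, the defocusing DSII equation, is completely integrable \cite{AH}. We write it as
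\begin{equation}\label{DS}
\begin{cases}
i\partial_tq+\D q=Vq,\\
\Delta V=4(\partial_1^2-\partial_2^2)|q|^2,\\
q(0,z)=q_0(z).
\end{cases}
\end{equation}
Here $z=x_1+ix_2$, $\partial=\frac12(\partial_1-i\partial_2)$, $\dbar=\frac12(\partial_1+i\partial_2)$, and
\[
\D=\partial^2+\dbar^2=\tfrac12(\partial_1^2-\partial_2^2).
\]
Other normalizations in the literature differ from ours by constant factors in $t$ and $q$.

The Cauchy problem is well understood when the mass $\int|q_0|^2$ is finite. Ghidaglia and Saut \cite{GS} developed the local theory in $L^2$. Inverse scattering gave global solutions for Schwartz data in the work of Beals and Coifman \cite{BC,BC89}, and for wider classes in the work of Sung \cite{Su} and Perry \cite{Pe}. Finally Nachman, Regev and Tataru \cite{NRT} proved a Plancherel theorem for the scattering transform, and deduced global well-posedness and scattering for all $L^2$ data. See \cite{NPT} for the next flow in the hierarchy.

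A wave train, however, need not have finite mass. Plane waves, line solitons and quasi-periodic patterns do not, and neither do their perturbations. The natural question for such data is whether every bounded smooth $q_0$ generates a global solution. There are three obstacles. The conserved quantities are infinite, and the large data bounds of \cite{NRT} deteriorate with the mass. There is no finite speed of propagation, so distant waves can focus at a point \cite{BPSS}. And the potential $V$ is nonlocal and in general unbounded.

The existing theory for data without decay is mostly one-dimensional. For KdV there are global solutions for small analytic quasi-periodic data \cite{DG}, for white noise \cite{KMV}, and for bounded data with enough bounded derivatives \cite{Ko}. Much of this work was prompted by a question of Deift \cite{De}; see also \cite{CKV}. For nonlinear Schr\"odinger equations the problem of bounded data was raised by Dodson, Soffer and Spencer \cite{DSS}. They obtained global solutions on the lattice and for a regularized nonlinearity, and local solutions for the equation itself on the line. Global solutions are also known under structural assumptions such as limit periodicity \cite{Oh}. In two dimensions we know of no global theorem for general bounded smooth data, either for \eqref{DS} or for the cubic Schr\"odinger equation.

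In this paper we prove such a theorem for \eqref{DS}, and we find the exact rate at which the amplitude can grow.

\subsection{The Scattering Transform with a Quadratic Phase}
Fix a radial $\psi\in C_c^\infty(\R^2)$ with $\psi(\eta)=1$ for $|\eta|\le1$ and $\psi(\eta)=0$ for $|\eta|\ge2$. For dyadic $K\ge1$ let $P_{\le K}$ be the multiplier with symbol $\psi(\eta/K)$. Put $P_1=P_{\le1}$, and $P_K=P_{\le K}-P_{\le K/2}$ for $K\ge2$. Waves of frequency $K$ travel a distance of order $K$ in unit time, so we measure them on discs of radius $K$:
\begin{equation}\label{Xs}
\|u\|_{[K]}=\sup_{z_0}\Big(K^{-2}\int_{B(z_0,K)}|u|^2\Big)^{1/2},\qquad
\|u\|_{X^s}=\sup_{K}K^s\|P_Ku\|_{[K]}.
\end{equation}
This is an $\ell^\infty$ version of the spaces of Marzuola, Metcalfe and Tataru \cite{MMT}. Let $H^s_{ul}$ be the uniformly local Sobolev space, with norm $\sup_{z_0}\|\psi(\cdot-z_0)u\|_{H^s}$. Then
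\[
H^s_{ul}\subset X^s\subset L^\infty\quad(s>2),\qquad \bigcap_sX^s=C_b^\infty,
\]
where $C_b^\infty$ is the space of smooth functions with all derivatives bounded. The linear flow preserves $X^s$, whereas in $H^s_{ul}$ it loses derivatives (compare \cite{ABZ}).

Given $a\in C_c^\infty(\C)$, let $m_1,m_2$ be the solution of
\begin{equation}\label{Jost}
\dbar m_1=a\,\ol{m_2},\qquad \dbar m_2=a\,\ol{m_1},\qquad (m_1,m_2)\to(1,0)\ \text{ at infinity},
\end{equation}
and put
\begin{equation}\label{b}
b(a)=\frac1\pi\int_{\R^2}a\,\ol{m_1}=\lim_{y\to\infty}y\,m_2(y).
\end{equation}
Up to conjugation and a constant, $b(a)$ is the scattering transform of $a$ at frequency zero. It is a nonlinear version of $\frac1\pi\int a$. We apply it to oscillatory integrands containing the factor
\[
E_t(y)=e^{i\re(y^2)/2t}.
\]
Our basic estimate is the following.

\begin{theorem}\label{ThmPhase}
Let $s>2$, $t_0>0$ and $\Lambda>0$. For all $t\ge t_0$ and all $p\in C_c^\infty(\C)$ with $\|p\|_{X^s}\le\Lambda$,
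\begin{equation}\label{phase}
|b(E_tp)|\le C(s,t_0,\Lambda)\,t^{\frac s{s-1}}.
\end{equation}
\end{theorem}

The constant does not depend on the support or the mass of $p$. The linear version of \eqref{phase} is false for every $s>2$. Indeed, the functions $p=\phi(y/t)\ol{E_t}$ with $\phi\in C_c^\infty$ are bounded in $C_b^\infty$ for $t\ge1$, while $\int E_tp=t^2\int\phi$.

The gain comes from the inequality $|m_2|<|m_1|$. If $a$ is supported in a disc of radius $\rho$, this inequality and the Schwarz lemma give $|b(a)|\le\rho$, however large $a$ is. This observation goes back to Astala and P\"aiv\"arinta \cite{AP}. Our task is to show that $E_tp$ behaves as if it were supported in a disc of radius $t^{s/(s-1)}$. We cannot treat the exterior of this disc by a Neumann series, because the available bounds for $m_1$ there are exponential in $t$. Instead we separate the low frequency parts of $m_1$ and $m_2$, and prove that their quotient is a bounded approximate solution of a Beltrami inequality. This is done in Section~\ref{SecDbar}.

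Quadratic phases entered the Calder\'on problem with the work of Bukhgeim \cite{Bu}. Astala, Faraco and Rogers \cite{AFR} noticed that the leading term in his method is a solution of the linear equation $i\partial_tu+\D u=0$. We use an exact nonlinear counterpart of this fact. If $q$ solves \eqref{DS} with data $p\in C_c^\infty$, then
\begin{equation}\label{lens-intro}
q(t,z)=\frac1{2t}\,b\big(E_t\,p(z+\cdot)\big),\qquad t>0.
\end{equation}
In Section~\ref{SecLens} we derive \eqref{lens-intro} from the description of the wave operator in \cite{BC,NRT} and the pseudoconformal symmetry \cite{Oz}.

\subsection{Global Well-Posedness for Non-Decaying Data}
We first specify $V$. Let $L$ be the multiplier with symbol $4(\eta_1^2-\eta_2^2)/|\eta|^2$, and let $G$ be the kernel of $LP_1$, so that $|\nabla^jG(z)|\lesssim\jp z^{-2-j}$. For $\varrho\in X^s$, $s>2$, define
\begin{equation}\label{Vdef}
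\V(\varrho)=\V_1(\varrho)+\sum_{K\ge2}LP_K\varrho,\qquad
\V_1(\varrho)(z)=\int\big(G(z-\zeta)-G(-\zeta)\big)\varrho(\zeta)\,d\zeta.
\end{equation}
This function grows at most logarithmically and solves $\Delta V=4(\partial_1^2-\partial_2^2)\varrho$. By Liouville's theorem, every other solution of sublinear growth differs from it by a constant. Adding a real function of $t$ to $V$ only multiplies $q$ by a phase $e^{i\vartheta(t)}$. Thus \eqref{Vdef} merely fixes this phase.

\begin{definition}\label{DefSol}
Let $s>2$. An $X^s$ solution of \eqref{DS} on an interval $I\ni0$ is a continuous function $q$ on $I\times\R^2$, with $\|q(t)\|_{X^s}$ locally bounded on $I$ and $q(0)=q_0$, such that $i\partial_tq+\D q=\V(|q|^2)q$ in the sense of distributions.
\end{definition}

Our main result is as follows.

\begin{theorem}[Global well-posedness]\label{ThmGWP}
Let $s>2$. For every $q_0\in X^s$, and in particular for every $q_0\in H^s_{ul}$, the problem \eqref{DS} has a unique $X^s$ solution on $\R$. It has the following properties, with $C=C(s,\|q_0\|_{X^s})$.
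\begin{enumerate}
\item Pointwise bound:
\begin{equation}\label{sup}
|q(t,z)|\le C\jp t^{\frac1{s-1}}\qquad\text{for all }t,z.
\end{equation}
\item Regularity: $\|q(t)\|_{X^s}\le\exp\big(C\jp t^{\frac{s+1}{s-1}}\big)$.
\item Stability: if $q_{0,n}$ is bounded in $X^s$ and converges to $q_0$ locally uniformly, then the corresponding solutions converge to $q$ locally uniformly on $\R\times\R^2$.
\end{enumerate}
\end{theorem}

Applying this for every $s$ gives:

\begin{corollary}
If $q_0\in C_b^\infty(\R^2)$, then $q(t)\in C_b^\infty(\R^2)$ for all $t\in\R$, and $\|q(t)\|_{L^\infty}\le C_\epsilon\jp t^\epsilon$ for every $\epsilon>0$.
\end{corollary}

The example after Theorem~\ref{ThmPhase} shows that the linear flow can amplify data in a bounded subset of $C_b^\infty$ by a factor of order $t$. So the nonlinearity suppresses almost all of this focusing. The next theorem shows that the exponent in \eqref{sup} is exact, and that $s$ cannot be taken below $2$.

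\begin{theorem}[Sharpness]\label{ThmSharp}
a) For every $s>2$ there is $q_0\in H^s_{ul}$ whose solution satisfies
\[
\limsup_{t\to\infty}\,t^{-\frac1{s-1}}\|q(t)\|_{L^\infty}>0.
\]
b) For $0<s<2$ there are $q_{0,n}\in C_c^\infty$ with $\|q_{0,n}\|_{H^s_{ul}}\to0$ and $|q_n(1,0)|\to\infty$.
\end{theorem}

We do not treat the endpoint $s=2$, nor the unbounded solutions that rougher data may produce. We also do not expect the bound in Theorem~\ref{ThmGWP}(2) to be sharp.

\subsection{Application to Almost Periodic Data}
The size of quasi-periodic data and the arithmetic of their frequencies play no role in Theorem~\ref{ThmGWP}. This leads to a two-dimensional answer to the existence part of Deift's question, for \eqref{DS} and smooth data.

\begin{theorem}\label{ThmQP}
a) Let $\omega:\R^2\to\R^d$ be linear with dense image in $\T^d$, and let $q_0(z)=Q_0(\omega z)$ with $Q_0\in C^\infty(\T^d)$. Then
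\[
q(t,z)=e^{i\vartheta(t)}Q(t,\omega z)
\]
for some real $\vartheta$ and some $Q\in C^\infty(\R\times\T^d)$.

b) If $q_0\in X^s$, $s>2$, is Bohr almost periodic, then so is $|q(t)|$ for every $t$.

c) If $q_0\in X^s$, $s>2$, depends only on $x_1$, then so does $q$. Up to a phase $e^{i\vartheta(t)}$, it solves $i\partial_tu+\frac12\partial_1^2u=4|u|^2u$.
\end{theorem}

By part c), the defocusing cubic Schr\"odinger equation on the line has global solutions obeying \eqref{sup} for all data in $H^s_{ul}(\R)$, $s>2$. We claim neither optimality nor priority for this one-dimensional statement, to which spectral methods such as those of \cite{Ko} may also apply.

\section{Estimates in Uniformly Local Spaces}\label{SecLocal}

This section does not use integrability. We show that the $L^\infty$ norm controls the $X^s$ norm of a solution, and that solutions are unique. Since $\V$ produces logarithmic growth, the uniqueness proof needs weights. The same difficulty occurs for bounded solutions of the Euler equations \cite{Se}.

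Fix $s>2$ and $\gamma_0=\frac12\min\{1,s-2\}$. For $0\le\gamma\le\gamma_0$ put
\[
\|u\|_{K,\gamma}=\|(K+|z|)^{-\gamma}u\|_{[K]},\qquad \|u\|_{X^s_\gamma}=\sup_KK^s\|P_Ku\|_{K,\gamma}.
\]
These norms decrease in $\gamma$, and $X^s_0=X^s$. Implicit constants in this section depend only on $s$. We write $u_K=P_Ku$, $u_{\le K}=P_{\le K}u$ and $u_{>K}=u-u_{\le K}$, with the convention $u_{\le K}=0$ for $K<1$.

Translation by $h$ increases $\|\cdot\|_{K,\gamma}$ by a factor of at most $1+|h|$, so
\begin{equation}\label{conv}
\|k*u\|_{K,\gamma}\le\|u\|_{K,\gamma}\int|k(h)|(1+|h|)\,dh.
\end{equation}
For $K'\ge K/16$ we have $\|u\|_{K,\gamma}\lesssim(K'/K)^{1+\gamma}\|u\|_{K',\gamma}$. Summing over $K'$ gives
\begin{equation}\label{tail}
\|u_{>K/16}\|_{K,\gamma}\le\sum_{K'>K/16}\|u_{K'}\|_{K,\gamma}\lesssim K^{-s}\|u\|_{X^s_\gamma}.
\end{equation}
Bernstein's inequality gives $|u_K(z)|\lesssim K^2(K+|z|)^\gamma\|u_K\|_{K,\gamma}$. Since $s>2+\gamma_0$, it follows that
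\begin{equation}\label{bern}
\|\jp z^{-\gamma}u\|_{L^\infty}\lesssim\|u\|_{X^s_\gamma},\qquad \|u_{>K}\|_{L^\infty}\lesssim K^{2-s}\|u\|_{X^s}.
\end{equation}

\begin{lemma}\label{LemProd}
We have
\begin{equation}\label{prod}
\|ug\|_{X^s_\gamma}\lesssim\|u\|_{X^s_\gamma}\|g\|_{L^\infty}+\|\jp z^{-\gamma}u\|_{L^\infty}\|g\|_{X^s},
\end{equation}
and, for $0\le\gamma'<\gamma\le\gamma_0$,
\begin{equation}\label{Vest}
\|\V(\varrho)\|_{X^s_\gamma}\lesssim\frac1{\gamma-\gamma'}\|\varrho\|_{X^s_{\gamma'}}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{prod}, write
\[
P_K(ug)=P_K(u_{>K/16}\,g)+P_K(u_{\le K/16}\,g_{>K/16})
\]
and apply \eqref{conv} and \eqref{tail}.

The terms with $K\ge2$ in \eqref{Vdef} are handled by \eqref{conv}. The kernel of $\V_1$ is bounded by $C(\jp{z-\zeta}^{-2}+\jp\zeta^{-2})$ when $|\zeta|\le2\jp z$, and by $C|z||\zeta|^{-3}$ otherwise. Hence
\[
|\V_1(\varrho)(z)|\lesssim\jp z^{\gamma'}\log(2+|z|)\,\|\jp\cdot^{-\gamma'}\varrho\|_{L^\infty}
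\lesssim\frac{\jp z^\gamma}{\gamma-\gamma'}\|\varrho\|_{X^s_{\gamma'}}.
\]
As $\V_1(\varrho)$ has Fourier support in $|\eta|\le2$, this proves \eqref{Vest}.
\end{proof}

\begin{lemma}\label{LemLin}
Let $u,\varrho\in L^\infty([0,T];X^s)$ be continuous in $(t,z)$, with $\varrho$ real. If $i\partial_tu+\D u=\V(\varrho)u+F$, then for $0\le t\le T$
\begin{align*}
\|u(t)\|_{X^s_\gamma}\lesssim\|u(0)\|_{X^s_\gamma}+\int_0^t\Big(&(1+\|\varrho\|_{L^\infty})\|u\|_{X^s_\gamma}\\
&+\|\varrho\|_{X^s}\|\jp z^{-\gamma}u\|_{L^\infty}+\|F\|_{X^s_\gamma}\Big)dt'.
\end{align*}
\end{lemma}

\begin{proof}
Fix $K$ and split $\V(\varrho)=W+W'$, where $W'$ is the sum of the terms $LP_{K'}\varrho$ with $K'>\max\{1,K/16\}$. Then $W$ is real. Since $\nabla G\in L^1$, and by \eqref{conv} and \eqref{tail},
\[
\|\nabla W\|_{L^\infty}\lesssim K\|\varrho\|_{L^\infty},\qquad\|W'\|_{[K]}\lesssim K^{-s}\|\varrho\|_{X^s}.
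\]
Comparing Fourier supports, we find
\[
(i\partial_t+\D-W)u_K=[P_K,W]u_{>K/16}+P_K(W'u)+F_K=:R_K.
\]
The kernel of the commutator is bounded by $\|\nabla W\|_{L^\infty}|z-\zeta|$ times the modulus of the kernel of $P_K$. Therefore
\[
K^s\|R_K\|_{K,\gamma}\lesssim\|\varrho\|_{L^\infty}\|u\|_{X^s_\gamma}+\|\varrho\|_{X^s}\|\jp z^{-\gamma}u\|_{L^\infty}+\|F\|_{X^s_\gamma}.
\]
Let $\chi=\psi((z-z_0)/K)$. Since $W$ is real, the energy inequality gives
\[
\|\chi u_K(t)\|_{L^2}\le\|\chi u_K(0)\|_{L^2}+\int_0^t\|[\D,\chi]u_K+\chi R_K\|_{L^2}\,dt'.
\]
The function $[\D,\chi]u_K$ is supported in $B(z_0,2K)$ and bounded by $C(K^{-1}|\nabla u_K|+|u_K|)$. By \eqref{conv}, $\|\nabla u_K\|_{K,\gamma}\lesssim K\|u_K\|_{K,\gamma}$. We multiply by $K^{s-1}(K+|z_0|)^{-\gamma}$ and take the supremum over $z_0$ and $K$.
\end{proof}

\begin{proposition}\label{PropLocal}
a) Every $X^s$ solution on $[0,T]$ satisfies
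\begin{equation}\label{tame}
\|q(t)\|_{X^s}\le C\|q_0\|_{X^s}\exp\Big(C\int_0^t\big(1+\|q(t')\|_{L^\infty}^2\big)\,dt'\Big),\qquad C=C(s).
\end{equation}
b) Two $X^s$ solutions on $[0,T]$ with the same data coincide.
\end{proposition}

\begin{proof}
a) Apply Lemma~\ref{LemLin} with $\gamma=0$, $u=q$ and $\varrho=|q|^2$. By \eqref{prod}, $\|\varrho\|_{X^s}\lesssim\|q\|_{L^\infty}\|q\|_{X^s}$. Gronwall's inequality gives \eqref{tame}.

b) The difference $u=q_1-q_2$ satisfies the equation in Lemma~\ref{LemLin} with
\[
\varrho=|q_1|^2,\qquad F=\V(u\,\ol{q_1}+\ol u\,q_2)\,q_2.
\]
Put $d_\gamma(t)=\|u(t)\|_{X^s_\gamma}$. By \eqref{bern} and Lemmas~\ref{LemProd} and~\ref{LemLin},
\[
d_\gamma(t)\le\frac{C_1}{\gamma-\gamma'}\int_0^td_{\gamma'}(t')\,dt',\qquad0\le\gamma'<\gamma\le\gamma_0,
\]
where $C_1$ depends on the norms of $q_1,q_2$ in $L^\infty([0,T];X^s)$. We iterate this $n$ times with steps $\gamma_0/n$, as in Ovsyannikov's argument:
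\[
d_{\gamma_0}(t)\le\Big(\frac{C_1n}{\gamma_0}\Big)^n\frac{t^n}{n!}\sup_{[0,T]}d_0.
\]
The right side tends to zero if $t<\gamma_0/(eC_1)$. Finitely many such steps cover $[0,T]$.
\end{proof}

\section{Frequency Separation and a d-bar Problem}\label{SecDbar}

Here we prove Theorem~\ref{ThmPhase}. The system \eqref{Jost} is equivalent to the two equations $\dbar m_\pm=\pm a\ol{m_\pm}$ for $m_\pm=m_1\pm m_2$. These have unique solutions tending to $1$ at infinity \cite[Lemma 3.2]{NRT}, and the solutions are smooth. We write $\dbar^{-1}$ for convolution with $1/\pi y$, and start with some classical facts.

\begin{lemma}\label{LemBasic}
We have $|m_2|<|m_1|$ everywhere. The quotient $w=m_2/m_1$ is holomorphic near infinity, where $w=b(a)/y+O(|y|^{-2})$. Moreover $|\dbar w|\le|a|$, and $m_1=\exp(\dbar^{-1}g)$ with $|g|=|a||w|$.
\end{lemma}

\begin{proof}
For $|c|=1$ the function $f=cm_1+\bar cm_2$ solves $\dbar f=a\bar f$. Interpret $\bar f/f$ as $0$ where $f=0$. Then $f\exp(-\dbar^{-1}(a\bar f/f))$ is entire and tends to $c$, so $f$ has no zeros. As $c$ is arbitrary, $|m_1|\ne|m_2|$ everywhere, and $|m_2|<|m_1|$ follows by continuity from infinity. The remaining claims follow from
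\[
\dbar m_1=\frac{a\,\ol{m_2}}{m_1}\,m_1,\qquad\dbar w=a\,\frac{\ol{m_1}}{m_1}(1-|w|^2).\qedhere
\]
\end{proof}

For the rest of the section $a=E_tp$, with $t\ge t_0$ and $\|p\|_{X^s}\le\Lambda$. Implicit constants depend only on $s,t_0,\Lambda$. In particular $|a|\lesssim1$. Define
\begin{equation}\label{Rdef}
\mathcal R=\sup_{r>0}\ r\Big(r^{-2}\int_{B(0,r)}|w|\Big)^2,\qquad
\rho=\max\big\{At^{\frac s{s-1}},\ \mathcal R^{1/2}\big\}.
\end{equation}
The number $\mathcal R$ is finite by Lemma~\ref{LemBasic}, although we have no uniform bound for it yet. The constant $A\ge1$ will be large, depending on $s,t_0,\Lambda$. Until the last step, implicit constants do not depend on $A$.

The local frequency of $E_t$ at $y$ has size $\xi(y)=|y|/t$. For $|y|\ge\rho$ we have
\begin{equation}\label{xi}
\xi(y)\ge At_0^{\frac1{s-1}},\qquad|y|\le\xi(y)^s.
\end{equation}
By increasing $A$ we may thus assume that $\rho$ and $\xi(y)$ are as large as we wish.

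We now introduce a filter which keeps the frequencies well below $\xi(y)$. Fix an integer $n\ge s$, and put $M=2n+4$ and $c_0=2^{-5n-2}$. Choose $\varphi\in C_c^\infty(\frac12,2)$ such that $\sum_{j\in\mathbb Z}\varphi(2^{-j}\tau)=1$ for $\tau>0$. For dyadic $\kappa$ let $\check\psi_\kappa$ be the kernel of $P_{\le\kappa}$, and put
\[
\varphi_\kappa(y)=\varphi\big(c_0\xi(y)/\kappa\big),\qquad k_\kappa(y)=\check\psi_\kappa(y)\,\psi(\kappa^{3/4}y).
\]
The kernel $k_\kappa$ is radial and supported in $|y|\le2\kappa^{-3/4}$, and
\begin{equation}\label{trunc}
\|k_\kappa-\check\psi_\kappa\|_{W^{1,1}}\lesssim_N\kappa^{-N}\qquad\text{for every }N.
\end{equation}
On $|y|\ge\rho$ define
\[
\Pi f=\sum_\kappa\varphi_\kappa\,(k_\kappa*f),\qquad h=\frac{\Pi m_2}{\Pi m_1}.
\]

\begin{lemma}\label{LemSlow}
Let $|y|\ge\rho$ and $\xi=\xi(y)$.

a) If $|y'-y|\le2\xi^{-1/2}$, then $|m_1(y')-m_1(y)|\le\frac12|m_1(y)|$.

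b) For $j=1,2$ we have $|\Pi m_j(y)-m_j(y)|\lesssim\xi^{-1/2}|m_1(y)|$.

c) The function $h$ is smooth, with $|h-w|\lesssim\xi^{-1/2}$ and $|h|\le2$. Near infinity $h=w$.
\end{lemma}

\begin{proof}
Let $\delta=|y'-y|\le\frac12$. By Lemma~\ref{LemBasic},
\[
|\log m_1(y')-\log m_1(y)|\lesssim\delta\int\frac{|w(\zeta)|}{|\zeta-y||\zeta-y'|}\,d\zeta.
\]
Since $|w|\le1$, the region $|\zeta|\le4|y|^2$ contributes $O(\log(|y|/\delta))$ to the integral. Outside this region we sum over dyadic radii $r\ge4|y|^2\ge\mathcal R$. By \eqref{Rdef} the contribution is at most $C\sum_r(\mathcal R/r)^{1/2}\lesssim1$. Using \eqref{xi}, we obtain
\begin{equation}\label{slow}
|\log m_1(y')-\log m_1(y)|\lesssim\delta\log(\xi/\delta).
\end{equation}
This gives a).

The bounds $|w|\le1$ and $|\dbar w|\lesssim1$, with the Cauchy--Pompeiu formula on $B(y,1)$, give $|w(y')-w(y)|\lesssim\delta\log(1/\delta)$. Together with \eqref{slow} this shows that for $\delta\lesssim\xi^{-3/4}$
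\[
|m_j(y')-m_j(y)|\lesssim\xi^{-1/2}|m_1(y)|,\qquad j=1,2.
\]
Now b) follows from \eqref{trunc}, and b) implies the bounds in c). Near infinity the $m_j$ are holomorphic. By the mean value property, $\Pi$ then multiplies both by the same factor, so $h=w$.
\end{proof}

The next lemma is the heart of the proof. It shows that $\dbar h$ is much smaller than the oscillation of $h$ at scale $1/\xi$, up to an error which involves only the high frequencies of $p$. Put
\[
\Omega_\xi(y)=\xi^2\jp{\xi y}^{-M}.
\]

\begin{lemma}\label{LemKey}
Let $|y_0|\ge2\rho$ and $\xi=\xi(y_0)$. Let $\kappa_0$ be the dyadic number in $(c_0\xi/8,c_0\xi/4]$. Then
\begin{equation}\label{key}
|\dbar h(y_0)|\lesssim\xi^{-1}\int_{|y|\le1}|h(y_0+y)-h(y_0)|\,\Omega_\xi(y)\,dy+\varepsilon(y_0),
\end{equation}
where
\[
\varepsilon(y_0)=\xi^{-s}+\int_{|y|\le1}|p_{>\kappa_0/4}(y_0+y)|\,\Omega_\xi(y)\,dy.
\]
\end{lemma}

\begin{proof}
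Write $\varepsilon=\varepsilon(y_0)$ and $d=\xi^{-1/2}$, and let $X$ be the integral in \eqref{key}. We use the norm
\[
\|F\|_*=\int|F(y)|\,\Omega_\xi(y-y_0)\,dy.
\]
Multiplication by bounded functions is bounded in this norm. So is any Fourier multiplier $\sigma(D/\xi)$ with $\sigma$ in a bounded subset of $C_c^\infty$, because $\Omega_\xi(y+y')\lesssim\jp{\xi y'}^M\Omega_\xi(y)$. Such multipliers also satisfy
\begin{equation}\label{pt}
|\sigma(D/\xi)F(y_0)|\lesssim\|F\|_*.
\end{equation}
By the choice of $M$, a function bounded by $d^{-1}$ and vanishing on $B(y_0,d/2)$ has norm $O(\xi^{-s})$.

\medskip
\textbf{Step 1: Localization.}
The pairs $(m_2,\ol{m_1})$ and $(m_1,\ol{m_2})$ both solve the complex linear system $\dbar\alpha=a\beta$, $\partial\beta=\bar a\alpha$. Let $\chi=\psi((y-y_0)/d)$, and put
\[
\alpha=\chi\,\frac{m_2-h(y_0)m_1}{m_1(y_0)},\qquad\beta=\chi\,\frac{\ol{m_1}-h(y_0)\ol{m_2}}{m_1(y_0)}.
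\]
By Lemma~\ref{LemSlow}, $|\alpha|+|\beta|\lesssim1$. On $B(y_0,d/2)$ we have $\Pi\alpha=(h-h(y_0))\,\Pi m_1/m_1(y_0)$. Therefore
\begin{equation}\label{alpha-h}
|\dbar h(y_0)|\lesssim|\dbar\Pi\alpha(y_0)|,\qquad\|\mathbf 1_{B(y_0,d/2)}\Pi\alpha\|_*\lesssim X.
\end{equation}

Expanding the phase at $y_0$ gives $E_t=e^{i\eta_0\cdot y}\tilde E$. Here $\eta_0\in\R^2$ has length $\xi$, and $\tilde E$ is a unimodular constant times $E_t(y-y_0)$. Let $\tilde\chi=\psi((y-y_0)/2d)$, and define
\[
a_0=p_{\le\kappa_0/4}\cdot(\tilde\chi\tilde E)_{\le\kappa_0/4}.
\]
This function is bounded and has Fourier support in $|\eta|\le\kappa_0$. Since $|\nabla^j(\tilde\chi\tilde E)|\lesssim_jd^{-j}$, on the support of $\chi$ we have
\[
|a-e^{i\eta_0\cdot y}a_0|\lesssim|p_{>\kappa_0/4}|+\xi^{-s}.
\]
The terms containing $\nabla\chi$ have norm $O(\xi^{-s})$. We conclude that on all of $\R^2$
\begin{equation}\label{local}
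\dbar\alpha=e^{i\eta_0\cdot y}a_0\beta+e_1,\qquad\partial\beta=e^{-i\eta_0\cdot y}\,\ol{a_0}\,\alpha+e_2,\qquad\|e_1\|_*+\|e_2\|_*\lesssim\varepsilon.
\end{equation}

\medskip
\textbf{Step 2: Two frequency estimates.}
For $0\le j\le5n+5$ put
\[
Q_j=P_{\le2^j\kappa_0},\qquad Y_j=\|\dbar Q_j\alpha\|_*.
\]
By \eqref{local}, $Y_j\lesssim1$.

Let $j\le5n$, and apply $Q_j$ to the first equation in \eqref{local}. Only the frequencies of $\beta$ within distance $2^{j+2}\kappa_0$ of $-\eta_0$ contribute. So we may replace $\beta$ by $S\beta$, where $S=e^{-i\eta_0\cdot y}Q_{j+2}\,e^{i\eta_0\cdot y}$. The symbol of $S$ is supported in $|\eta+\eta_0|\le2^{j+3}\kappa_0\le\xi/2$. Hence $\partial^{-1}S$ has norm $O(\xi^{-1})$. The second equation in \eqref{local} gives
\[
S\beta=\partial^{-1}S\big(e^{-i\eta_0\cdot y}\,\ol{a_0}\,Q_{j+4}\alpha+e_2\big),
\]
since the frequencies of $\alpha$ above $2^{j+4}\kappa_0$ do not contribute. Thus
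\begin{equation}\label{est1}
Y_j\lesssim\xi^{-1}\|Q_{j+4}\alpha\|_*+\varepsilon,\qquad0\le j\le5n.
\end{equation}

Next let $0\le l,l'<j\le5n+5$. The symbol of $Q_l-Q_{l'}$ vanishes for $|\eta|\le\kappa_0$, and that of $Q_j$ equals $1$ on its support. Consequently
\begin{equation}\label{est2}
(Q_l-Q_{l'})\alpha=\dbar^{-1}(Q_l-Q_{l'})\,\dbar Q_j\alpha,\qquad\|(Q_l-Q_{l'})\alpha\|_*\lesssim\xi^{-1}Y_j.
\end{equation}

\medskip
\textbf{Step 3: Iteration.}
The only $\varphi_\kappa$ that do not vanish on $B(y_0,d/2)$ are among the four functions $\varphi^l=\varphi_{2^l\kappa_0}$, $1\le l\le4$. On this disc $\sum_l\varphi^l=1$ and $|\nabla\varphi^l|\lesssim1$. By \eqref{trunc},
\begin{equation}\label{PiQ}
\Pi\alpha=\sum_{l=1}^4\varphi^lQ_l\alpha+O(\xi^{-s})\qquad\text{in }C^1(B(y_0,d/2)).
\end{equation}
Outside the disc we use $|Q_{j+4}\alpha|\lesssim1$. Combining \eqref{alpha-h}, \eqref{est2} and \eqref{PiQ}, we get
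\[
\|Q_{j+4}\alpha\|_*\lesssim X+\xi^{-1}Y_{j+5}+\xi^{-s},\qquad0\le j\le5n.
\]
Inserting this into \eqref{est1} gives
\[
Y_j\lesssim\xi^{-1}X+\varepsilon+\xi^{-2}Y_{j+5}.
\]
We apply this for $j=5,10,\dots,5n$. Since $Y_{5n+5}\lesssim1$ and $\xi^{-2n}\le\varepsilon$, we arrive at
\[
Y_5\lesssim\xi^{-1}X+\varepsilon.
\]
Finally we differentiate \eqref{PiQ}, and use $\sum_l\dbar\varphi^l=0$:
\[
\dbar\Pi\alpha=\sum_{l=1}^4\Big(\varphi^l\,Q_l\,\dbar Q_5\alpha+(\dbar\varphi^l)\,(Q_l-Q_0)\alpha\Big)+O(\xi^{-s}).
\]
By \eqref{pt} and the identity in \eqref{est2}, the sum is $O(Y_5)$ at $y_0$. In view of \eqref{alpha-h}, this proves \eqref{key}.
\end{proof}

It remains to prove a substitute for the Schwarz lemma for bounded solutions of \eqref{key}.

\begin{proof}[Proof of Theorem~\ref{ThmPhase}]
Let $\theta$ be smooth, with $0\le\theta\le1$, $\theta=0$ for $|y|\le2\rho$, $\theta=1$ for $|y|\ge3\rho$ and $|\nabla\theta|\lesssim1/\rho$. Put $H=\theta h$. This function is smooth on $\C$ and equals $w$ near infinity. Hence $\dbar H$ has compact support, and
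\begin{equation}\label{H}
H=\dbar^{-1}\dbar H,\qquad b(a)=\frac1\pi\int\dbar H,\qquad\|\nabla H\|_{L^2}=2\|\dbar H\|_{L^2}<\infty.
\end{equation}
Since $|h|\le2$, Lemma~\ref{LemKey} gives, for $|y|\ge2\rho$ and $\xi=\xi(y)$,
\[
|\dbar H(y)|\lesssim\frac1\rho\mathbf 1_{|y|\le4\rho}+\xi^{-1}\int|H(y+y')-H(y)|\,\Omega_\xi(y')\,dy'+\varepsilon(y).
\]

Consider the annuli $\mathcal A_r=\{r\le|y|<2r\}$, with $r=2^l\rho$ and $l\ge1$. On $\mathcal A_r$ we have $\xi\approx r/t$, and $\kappa_0$ takes a bounded number of values, all comparable to $r/t$. For $\kappa\approx r/t\lesssim r$, the definition \eqref{Xs} gives
\[
\|p_{>\kappa}\|_{L^2(B(0,3r))}\lesssim\sum_{K>\kappa}(r+K)K^{-s}\lesssim r\kappa^{-s}.
\]
Therefore $\|\varepsilon\|_{L^2(\mathcal A_r)}\lesssim r(t/r)^s$. Also $\|H(\cdot+y')-H\|_{L^2}\le|y'|\|\nabla H\|_{L^2}$, and $\int|y'|\Omega_\xi\,dy'\lesssim\xi^{-1}$. It follows that
\begin{equation}\label{annulus}
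\|\dbar H\|_{L^2(\mathcal A_r)}\lesssim\mathbf 1_{r\le4\rho}+(t/r)^2\|\nabla H\|_{L^2}+r(t/r)^s.
\end{equation}
By \eqref{Rdef} we have $\rho(t/\rho)^s\le1$. Summing \eqref{annulus} over $r$ and using \eqref{H}, we get
\[
\|\nabla H\|_{L^2}\lesssim1+(t/\rho)^2\|\nabla H\|_{L^2}.
\]
For large $A$ the last term can be absorbed, by \eqref{xi}. Thus $\|\nabla H\|_{L^2}\lesssim1$.

Now we sum \eqref{annulus} again, this time with the weight $r$. The series converges because $s>2$:
\[
\|\dbar H\|_{L^1}\lesssim\sum_rr\|\dbar H\|_{L^2(\mathcal A_r)}\lesssim\rho+\frac{t^2}\rho+\rho^2(t/\rho)^s\lesssim\rho.
\]
By \eqref{H} this yields
\begin{equation}\label{brho}
|b(a)|\lesssim\rho,\qquad\int_{B(0,r)}|H|\lesssim r\rho\quad\text{for all }r>0.
\end{equation}

We still have to bound $\rho$. For $r\ge\rho$, Lemma~\ref{LemSlow} c) and \eqref{brho} give
\[
r^{-2}\int_{B(0,r)}|w|\lesssim\frac{\rho^2}{r^2}+\frac\rho r+\Big(\frac tr\Big)^{1/2}\lesssim\Big(\frac\rho r\Big)^{1/2}.
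\]
For $r\le\rho$ the same bound holds because $|w|\le1$. Hence $\mathcal R\lesssim\rho$. If $\rho=\mathcal R^{1/2}$, this says that $\rho\lesssim1$. So in either case $\rho\lesssim At^{s/(s-1)}$, and \eqref{phase} follows from \eqref{brho}.
\end{proof}

\section{The Scattering Transform and the DSII Flow}\label{SecLens}

In this section the data have compact support, and we take $V=L|q|^2$. Let $U(t)=e^{it\D}$ be the linear flow. For $t>0$,
\begin{equation}\label{free}
U(t)f(z)=\frac1{2\pi t}\int E_t(y)f(z+y)\,dy.
\end{equation}
We quote the following result from \cite{BC,BC89} and \cite[Theorems 1.4 and 1.6]{NRT}. The constants in \eqref{DS} are those for which \eqref{Jost} is the associated spectral problem.

\begin{theorem}[Beals--Coifman, Nachman--Regev--Tataru]\label{ThmKnown}
For $u_0\in C_c^\infty$, the equation \eqref{DS} with $V=L|u|^2$ has a global solution $u\in C^1(\R;\mathscr S)$. It is unique in $C_tL^2\cap L^4_{t,z}$ on compact time intervals. There is $u_+\in\mathscr S$ such that
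\[
\|u(t)-U(t)u_+\|_{L^2}\to0\qquad\text{as }t\to\infty,
\]
and the Fourier transform of $u_+$ is the conjugate of the scattering transform of $u_0$. At frequency zero this reads\footnote{As a check on the normalization, the cubic terms on the two sides of \eqref{wave} have the same symmetrized symbol $4\,\eta\cdot\eta'/(|\eta|^2|\eta'|^2)$, where $\eta,\eta'$ are the frequencies of the two unconjugated factors.}
\begin{equation}\label{wave}
\frac1\pi\int u_+=b(u_0).
\end{equation}
\end{theorem}

\begin{lemma}\label{LemLens}
Let $q$ be the solution in Theorem~\ref{ThmKnown} with data $p\in C_c^\infty$. Then \eqref{lens-intro} holds.
\end{lemma}

\begin{proof}
By translation we may take $z=0$. Fix $t>0$. For a function $u$ on $[0,t)\times\R^2$, define its pseudoconformal transform by
\[
\mathcal Cu(T,y)=\lambda\,E_{t+T}(y)\,u(\lambda T,\lambda y),\qquad\lambda=\frac t{t+T},\quad T\ge0.
\]
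A direct computation gives
\[
(i\partial_T+\D)\,\mathcal Cu=\lambda^2\,\mathcal C\big((i\partial_t+\D)u\big).
\]
Since $L$ commutes with dilations, $\mathcal C$ maps solutions of \eqref{DS} to solutions. It also maps linear solutions to linear solutions, and it preserves the $L^2$ norm on each time slice.

Let $v(\tau)=U(\tau-t)q(t)$. As $T\to\infty$ we have $\lambda T\to t$, so
\[
\|\mathcal Cq(T)-\mathcal Cv(T)\|_{L^2}=\|q(\lambda T)-v(\lambda T)\|_{L^2}\to0.
\]
Now $\mathcal Cq$ is the nonlinear solution with data $E_tp$, and $\mathcal Cv$ is the linear solution with data $E_tv(0)$. Thus $u_+=E_tv(0)$ when $u_0=E_tp$. By \eqref{wave} and \eqref{free},
\[
b(E_tp)=\frac1\pi\int E_t\,v(0)=2t\,v(t,0)=2t\,q(t,0).\qedhere
\]
\end{proof}

For these solutions $L|q|^2-\V(|q|^2)$ is a real continuous function of $t$ alone. After multiplication by a phase $e^{i\vartheta(t)}$, they are therefore $X^s$ solutions in the sense of Definition~\ref{DefSol}, for every $s>2$.

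\section{Application to Defocusing DSII}

\begin{proof}[Proof of Theorem~\ref{ThmGWP}]
The equation is invariant under $q(t)\mapsto\ol{q(-t)}$, so it is enough to consider $t\ge0$. Uniqueness is Proposition~\ref{PropLocal} b).

\medskip
\textbf{Uniform bounds.}
Let $q_0\in C_c^\infty$ with $\|q_0\|_{X^s}\le\Lambda$. By \eqref{bern}, \eqref{tame} and a continuity argument, there is $t_0=t_0(s,\Lambda)>0$ such that $\|q(t)\|_{L^\infty}\le C(s,\Lambda)$ for $t\le t_0$. For $t\ge t_0$ we use Lemma~\ref{LemLens} and Theorem~\ref{ThmPhase}. Since the $X^s$ norm is translation invariant,
\[
|q(t,z)|=\frac1{2t}\big|b\big(E_t\,q_0(z+\cdot)\big)\big|\le C(s,\Lambda)\,t^{\frac1{s-1}}.
\]
This is (1). Inserting it into \eqref{tame} gives (2). The constants depend only on $s$ and $\Lambda$.

\medskip
\textbf{Compactness.}
Let $q_n$ be solutions which are bounded in $L^\infty([0,T];X^s)$ for each $T$. By \eqref{bern}, $\|(q_n)_{>K}\|_{L^\infty}\lesssim K^{2-s}$ uniformly in $n$. By the equation, for each $K$ the functions $(q_n)_{\le K}$ are uniformly Lipschitz in $(t,z)$ on compact sets. So a subsequence converges locally uniformly to a continuous function $q$, which inherits the $L^\infty$ and $X^s$ bounds.

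By dominated convergence, each term in \eqref{Vdef} with $\varrho=|q_n|^2$ converges to the corresponding term for $|q|^2$. The tails of the series are uniformly small. Hence $\V(|q_n|^2)\to\V(|q|^2)$ pointwise and locally boundedly, and $q$ is an $X^s$ solution.

\medskip
\textbf{Conclusion.}
Given $q_0\in X^s$, take the data $\psi(z/N)P_{\le N}q_0\in C_c^\infty$, with $N$ dyadic. By \eqref{prod} their $X^s$ norms are $O(\|q_0\|_{X^s})$, and by \eqref{bern} they converge to $q_0$ locally uniformly. The two previous steps give a solution satisfying (1) and (2).

For (3), the solutions with data $q_{0,n}$ satisfy (2) uniformly. Every subsequence therefore has a further subsequence converging to a solution with data $q_0$. By uniqueness the limit is $q$.
\end{proof}

The normalization \eqref{Vdef} is translation invariant up to an additive constant. So the solution with data $q_0(z+\cdot)$ equals $q(t,z+\cdot)$ up to a phase depending on $t$ and $z$. If we let $\Theta_t(q_0)=|q(t,0)|$, then
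\begin{equation}\label{cov}
|q(t,z)|=\Theta_t\big(q_0(z+\cdot)\big).
\end{equation}
By Theorem~\ref{ThmGWP}(3), $\Theta_t$ is continuous on bounded subsets of $X^s$ for locally uniform convergence.

\begin{proof}[Proof of Theorem~\ref{ThmSharp}]
Fix $\phi\in C_c^\infty$ with $\int\phi=2\pi$. Solving \eqref{Jost} by a Neumann series gives $b(\epsilon\phi)=2\epsilon+O(\epsilon^3)$ as $\epsilon\to0$. By scaling, $b(\mu^{-1}a(\cdot/\mu))=\mu\,b(a)$ for $\mu>0$. For $\lambda,T\ge1$ consider the data
\[
p(y)=\frac\epsilon{\lambda T}\,\phi\Big(\frac y{\lambda T}\Big)\,\ol{E_T(y)}.
\]
We have $|\nabla^jp|\lesssim_j\epsilon\lambda^{j-1}/T$. By interpolation and by Lemma~\ref{LemLens}, for small $\epsilon>0$,
\begin{equation}\label{example}
\|p\|_{H^s_{ul}}\lesssim\frac{\epsilon\lambda^{s-1}}T,\qquad\Theta_T(p)=\frac\lambda2|b(\epsilon\phi)|\approx\epsilon\lambda.
\end{equation}
Part b) follows by taking $T=1$, $\epsilon=\lambda^{-s/2}$ and $\lambda\to\infty$.

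For a), fix a small $\epsilon$, and let $p_n$ correspond to $\lambda=n$ and $T=T_n=n^{s-1}$. Then $p_n$ is bounded in $H^s_{ul}$, and $\Theta_{T_n}(p_n)\gtrsim T_n^{1/(s-1)}$. There is $\Lambda$ such that every sum of translates of distinct $p_n$, with supports at mutual distances at least $10$, has $H^s_{ul}$ and $X^s$ norms at most $\Lambda$.

By the continuity of $\Theta_{T_n}$, there is a radius $R_n$ with the following property. If $\|f\|_{X^s}\le\Lambda$ and $f=p_n$ on $B(0,R_n)$, then $\Theta_{T_n}(f)\ge\frac12\Theta_{T_n}(p_n)$. Enlarge $R_n$ so that $p_n$ is supported in $B(0,R_n-10)$. Choose points $z_n$ so that the discs $B(z_n,R_n)$ are disjoint, and put
\[
q_0=\sum_np_n(\cdot-z_n).
\]
Then \eqref{cov} gives $|q(T_n,z_n)|\gtrsim T_n^{1/(s-1)}$ for all $n$.
\end{proof}

\section{Application to Almost Periodic and One-Dimensional Data}

\begin{proof}[Proof of Theorem~\ref{ThmQP}]
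a) Let $\D_\omega$ and $L_\omega$ be the Fourier multipliers on $\T^d$ obtained by evaluating the symbols of $\D$ and $L$ at $\omega^Tk$, $k\in\mathbb Z^d\setminus\{0\}$. Both are taken to annihilate constants. Consider
\begin{equation}\label{hull}
i\partial_tQ+\D_\omega Q=WQ,\qquad W=L_\omega|Q|^2,\qquad Q(0)=Q_0.
\end{equation}
For integers $m>d/2$ the space $H^m(\T^d)$ is an algebra, on which $e^{it\D_\omega}$ is unitary and $L_\omega$ is bounded. So \eqref{hull} is locally well-posed in $H^m$.

By transference \cite{CW}, $L_\omega$ is bounded on $L^r(\T^d)$ for $1<r<\infty$. Let $\mu,\nu$ be multi-indices with $\mu\ne0$ and $|\mu|+|\nu|=j\le m$. The Gagliardo--Nirenberg inequalities give
\[
\|\partial^\mu W\,\partial^\nu Q\|_{L^2}\lesssim\|\partial^\mu|Q|^2\|_{L^{2j/|\mu|}}\|\partial^\nu Q\|_{L^{2j/|\nu|}}\lesssim\|Q\|_{L^\infty}^2\|Q\|_{H^m}.
\]
The terms with $\mu=0$ do not enter the energy identity, because $W$ is real. Therefore
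\[
\Big|\frac d{dt}\|Q\|_{H^m}\Big|\lesssim_m\|Q\|_{L^\infty}^2\|Q\|_{H^m},
\]
and $Q$ remains smooth as long as it remains bounded.

On its interval of existence, $Q(t,\omega z)$ solves \eqref{DS} with the bounded potential $W(t,\omega z)$. By Liouville's theorem and uniqueness, it agrees with $q$ up to a phase $e^{i\vartheta(t)}$. Since $\omega$ has dense image, $\|Q(t)\|_{L^\infty}=\|q(t)\|_{L^\infty}$. By \eqref{sup} this is bounded on bounded time intervals, so $Q$ is global.

b) The uniform closure of the set of translates of $q_0$ is compact in $L^\infty$ and bounded in $X^s$. Hence $\Theta_t$ is uniformly continuous on it. By \eqref{cov}, for every $\epsilon>0$ there is $\delta>0$ such that each $\delta$-almost period of $q_0$ is an $\epsilon$-almost period of $|q(t)|$.

c) By \eqref{cov}, $|q|$ does not depend on $x_2$. By Liouville's theorem, $\V(|q|^2)=4|q|^2+c(t)$ for a real function $c$. In particular this potential does not depend on $x_2$. So every translate of $q$ in the $x_2$ direction is an $X^s$ solution with data $q_0$, and equals $q$ by uniqueness. Multiplying by $\exp(i\int_0^tc)$ gives the stated equation.
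\end{proof}

\end{document}
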